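\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OK}{{\overline K}}
\newcommand{\OX}{{\overline X}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Relative Bogomolov conjecture for high fibered powers]
{Relative Bogomolov conjecture for high fibered powers in positive characteristic}
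\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Bogomolov conjecture over global function fields, up to a
constant factor in the dimension, for the fibered powers of every simple abelian
scheme of maximal variation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about points of small height on a family of abelian varieties in
characteristic $p$. The base of the family may have any dimension, and it need
not be complete. We show that a subvariety with dense small points in a high
fibered power of the family contains a dense set of curves along which the family
is constant up to isogeny. We use the points over a large finite field in place
of the Betti map. The tools are interpolation determinants and Deligne's theorem
on weights.

\subsection{Abelian schemes and heights}

Let $k=\overline{\F}_p$. Let $X$ be a variety of dimension $n\geq 1$ over $k$,
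with a fixed locally closed embedding in a projective space. Let $\sA\to X$ be an
abelian scheme of relative dimension $g\geq1$, and let $\sL$ be a symmetric and
relatively ample line bundle on $\sA$. We call $\sA$ \emph{simple} if its
geometric generic fiber is simple.

\subsubsection{Limit forms}

For a curve $C\subset X$, let $\hat h_C$ be the canonical height on $\sA(k(C))$
attached to $\sL$, where every place of $k(C)/k$ has weight $1$. Let
$\Gamma\subset\sA(X)$ be a free subgroup of rank $m$. Then $\hat h_C$ defines a
positive semidefinite quadratic form on $\Gamma_\R=\Gamma\otimes\R$.

A sequence of curves $C_i\subset X$ is \emph{generic} if each proper closed subset
of $X$ contains $C_i$ for only finitely many $i$. A {\bf limit form} of $\Gamma$
is a quadratic form
\begin{equation}\label{limit}
G=\lim_{i\to\infty}\frac{\hat h_{C_i}}{\deg C_i}
\end{equation}
on $\Gamma_\R$, where $(C_i)$ is generic. The forms $\hat h_{C_i}/\deg C_i$ are
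always bounded (see \S\ref{sec normal}), so every generic sequence has a
subsequence along which the limit exists.

\subsubsection{Maximal variation}

A curve $C\subset X$ is {\bf isotrivial} if $\sA\times_X\overline{k(C)}$ is
\emph{isogenous} to an abelian variety defined over $k$. We say that $\sA$ has
{\bf maximal variation} if the union of the isotrivial curves is not Zariski dense
in $X$. For example, this holds if the generic fiber is ordinary and the moduli
map of $(\sA,\sL)$ is generically finite onto its image (see Lemma
\ref{ordinary}).

\subsubsection{Small points}

Let $K=k(B)$ be the function field of a smooth projective curve. Let $\sA\to S$ be
an abelian scheme over a quasi-projective variety $S$ over $K$, with a line bundle
$\sL$ as above. It extends to a model $\sS\to B$ of $S$, which is a variety over
$k$. We say that $\sA\to S$ has maximal variation if this extension does.

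Let $\sA^m$ be the $m$-th fibered power of $\sA$ over $S$. For
$y\in\sA^m(\OK)$, let $\hat h(y)$ be the sum of the fiberwise canonical heights
of the $m$ coordinates of $y$, normalized relative to $K$. A subvariety
$Y\subset \sA^m$ \emph{has dense small points} if
$\{y\in Y(\OK):\hat h(y)<\epsilon\}$ is Zariski dense in $Y$ for every
$\epsilon>0$. It has \emph{independent coordinates} if the $m$ coordinates of its
generic point are linearly independent over $\Z$. This is the case whenever $Y$
dominates $S$ and its generic fiber lies in no proper algebraic subgroup.

\subsection{Relative Bogomolov conjecture}

The relative Bogomolov conjecture was formulated over $\overline\Q$ by
Dimitrov--Gao--Habegger \cite{DGH22}, after a conjecture of Zhang \cite{Zha} for
one-parameter families. For $\sA^m$, it predicts that a subvariety $Y$ which
dominates $S$, lies generically in no proper algebraic subgroup, and has dense
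small points satisfies $\dim Y\geq gm$. In characteristic $p$ some variation must
be assumed, because every subvariety defined over $k$ has dense torsion points.
We prove a lower bound for $\dim Y$ which is linear in $m$.

\begin{thm}\label{thm bog}
Let $\sA\to S$ be a simple abelian scheme of relative dimension $g$ and of maximal
variation, over a quasi-projective variety $S$ over $K$. Let $Y\subset\sA^m$ be a
subvariety which dominates $S$ and has independent coordinates. Assume that
\begin{equation}\label{range}
m\geq 160g^2(g^2+\dim Y+1).
\end{equation}
Let $h$ be the Weil height of a projective embedding of $Y$. Then there are a
dense open subset $U\subset Y$ and a constant $c>0$ such that
$$\hat h(y)\geq c\,(1+h(y)),\qquad y\in U(\OK).$$
In particular, $Y$ does not have dense small points.
\end{thm}

For ordinary families we also identify the exceptions. Let $\mathfrak A$ be the
universal abelian scheme over the moduli space over $k$ of principally polarized
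abelian varieties of dimension $g$, with a full level structure of level at least
$3$ and prime to $p$.

\begin{thm}\label{thm ord}
Let $Y$ be a subvariety of $\mathfrak A^m_{\OK}$ with independent coordinates
which satisfies \eqref{range}. Assume that the abelian variety at the generic
point of $Y$ is ordinary and geometrically simple. Then $Y$ has dense small points
if and only if $Y$ is defined over $k$.
\end{thm}

Both theorems follow from the case $G=0$ of our main result.

\begin{thm}\label{thmmain}
Let $\sA\to X$ be a simple abelian scheme of relative dimension $g$ over a
quasi-projective variety of dimension $n$ over $k$. Let $\Gamma\subset\sA(X)$ be a
free subgroup of rank $m\geq160g^2(g^2+n)$. Assume that $\Gamma$ has a limit form
$G$ of rank
$$\rho\leq \frac{m}{10g(n+1)}.$$
Then the isotrivial curves are Zariski dense in $X$. If $G=0$, then the isotrivial
curves on which all elements of $\Gamma$ are torsion are Zariski dense in $X$.
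\end{thm}

The general case gives a specialization theorem over bases of any dimension.

\begin{cor}\label{cor spec}
Let $\sA\to X$ be simple and of maximal variation, and let $P_1,\dots,P_m$ be
linearly independent sections with $m\geq160g^2(g^2+n)$. Then there are a dense
open subset $U\subset X$ and $c>0$ with the following property. For every curve
$C$ meeting $U$, more than $m/(10g(n+1))$ eigenvalues of the Gram matrix of
$P_1,\dots,P_m$ for $\hat h_C$ are at least $c\deg C$.
\end{cor}

These results fall short of the full conjecture. The bound on $\dim Y$ is weaker
than the predicted one by a factor of order $g^3$ for large $m$, and we obtain
nothing for a single section. The proof also needs the constant field to be
$\overline\F_p$.

We now place the results among earlier work. For a single abelian variety over a
function field, the subvarieties with dense small points were classified in every
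characteristic by Xie--Yuan \cite{XY}, completing work of Gubler, Yamaki,
Gao--Habegger and Cantat--Gao--Habegger--Xie. Lin--Lu--Yap \cite{LLY} recently
made that theorem uniform in every characteristic. Their result bounds from below
the canonical height of a subvariety of one fiber. It does not exclude a dense set
of small points spread over many fibers, which is the subject of the relative
conjecture.

In characteristic $0$, the relative conjecture was proved for fibered products of
elliptic curves by K\"uhne \cite{Kuh}, after DeMarco--Mavraki \cite{DM}. Its
analogue for torsion points was proved by Gao--Habegger \cite{GH}.

Height inequalities as in Theorem \ref{thm bog} begin with Silverman's
specialization theorem over a curve \cite{Sil}. Over a general base,
Dimitrov--Gao--Habegger \cite{DGH21} proved such an inequality for non-degenerate
subvarieties, and Yuan--Zhang \cite{YZ} proved one in every characteristic under
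a bigness hypothesis. In characteristic $0$ these hypotheses are checked by Gao's
theorem on the rank of the Betti map \cite{Gao}, which rests on functional
transcendence. That method is not available in characteristic $p$, and Theorem
\ref{thmmain} is a substitute for it when there are many sections.

\subsection{Plan of proof}

To explain the idea, take $G=0$. Let $\F_q$ be a large field of definition. Since
$m$ is large, a box $\Sigma\subset\Gamma$ whose side $J$ is a small power of $q$
has far more than $q^g$ elements. At any $x\in X(\F_q)$, the sections in $\Sigma$
take only $O(q^g)$ values. So they lie on a hypersurface of degree $O(q)$ in
$\sA_x$, although they lie on no such hypersurface at the generic point. The
interpolation determinants which express this condition vanish to high order at
all of the roughly $q^n$ points of $X(\F_q)$.

By B\'ezout's theorem, these determinants have $O((qJ^2)^n)$ isolated common zeros
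of this order. The hypothesis $G=0$ saves almost a whole factor $qJ^2$. Hence most
points of $X(\F_q)$ lie on positive-dimensional components of the common zero
locus. The intersection theory is in \S\ref{sec int}, and the determinants are in
\S\ref{sec det}.

Next we compare two boxes of different sizes. This shows that a typical component
has small degree, and that $\Gamma$ restricts on it to a finite group of order
nearly $q^g$. The number $\#\sA_y(\F_q)$ is a multiple of that order, so it is
constant along the component. If the trace of Frobenius is nearly extremal at one
point of the component, it is therefore nearly extremal at all of them. By
Deligne's theorem, the geometric monodromy is then trivial. This last step is
prepared in \S\ref{sec frob}, and the proof is assembled in \S\ref{sec final}.

Several of the techniques are borrowed. Auxiliary functions vanishing at all
rational points come from Stepanov's method \cite{Bom}. The divisibility of
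interpolation determinants is the basis of the determinant method \cite{HB}. The
zero estimate is due to Masser--W\"ustholz \cite{MW} and Philippon \cite{Phi}. The
use of a common component of two nested zero loci is taken from there and from
Faltings' product theorem \cite{Fal}. The generators in Lemma \ref{digits} follow
Looper \cite{Loo}. That a group of large rank has a large reduction at most places
is an idea of Gupta--Murty \cite{GM}. Passing from height zero to torsion by
intersection theory is the strategy of \cite{XY}.

\subsection{Notation and Terminology}
\begin{itemize}
\item Varieties are integral. Subvarieties and curves in a variety are closed.
The generic point of $Z$ is $\eta_Z$.
\item Tensor products of line bundles are often written additively.
\item The notations $u\ll v$ and $u=O(v)$ mean $|u|\leq cv$. The constant $c$ may
depend on $X,\sA,\sL,\Gamma,G$ and on the choices fixed in \S\ref{sec normal}. It
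never depends on $q$, or on a varying curve, degree or subset of $\Gamma$.
\item For a subset $\Sigma$ of an abelian group, $\Sigma(j)$ is the set of sums of
$j$ elements of $\Sigma$, and $\Sigma(0)=\{0\}$.
\end{itemize}

\section{Intersections with multiplicities}\label{sec int}

In this section, $\OX$ is a projective variety of dimension $n$ over an
algebraically closed field, $X\subset\OX$ is a dense open subset, and $M$ is a
globally generated line bundle on $\OX$. For a subvariety $Z$ of $X$ with closure
$\overline Z$, put $\deg Z=M^{\dim Z}\cdot\overline Z$. For line bundles $N,N'$ on
$\OX$, write $N'\preceq N$ if $N'\cdot\overline C\leq N\cdot\overline C$ for every
curve $C\subset X$. We need the following form of B\'ezout's inequality.

\begin{pro}\label{bezout}
Let $N$ be globally generated. Let $(s_\alpha)$ be a family of global sections of
line bundles $N_\alpha\preceq N$. Let $Z_1,\dots,Z_l$ be distinct irreducible
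components of codimension $c$ of their common zero set in $X$. Assume that every
$s_\alpha$ vanishes to order at least $\mu\geq1$ at every $\eta_{Z_i}$. Then
$$\mu^c\sum_{i=1}^l\deg Z_i\leq N^c\cdot M^{n-c}.$$
\end{pro}

We begin with a comparison of intersection numbers.

\begin{lem}\label{compare}
Assume $N'\preceq N$. Let $Y\subset\OX$ be a subvariety of dimension $e\geq1$
which meets $X$, and let $H_1,\dots,H_{e-1}$ be globally generated. Then
$$N'\cdot H_1\cdots H_{e-1}\cdot Y\leq N\cdot H_1\cdots H_{e-1}\cdot Y.$$
\end{lem}

\begin{proof}
General members of $|H_1|,\dots,|H_{e-1}|$ meet both $Y$ and $Y\setminus X$
properly. So $H_1\cdots H_{e-1}\cdot Y$ is represented by an effective $1$-cycle
all of whose components meet $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bezout}]
Let $e_i(Y)$ be the multiplicity of a cycle $Y$ at $\eta_{Z_i}$. For
$0\leq j\leq c$ we construct an effective cycle $Y_j$ of codimension $j$, each
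component of which contains some $Z_i$, such that
$$e_i(Y_j)\geq\mu^j\ \text{ for all }i,\qquad
Y_j\cdot N^{c-j}\cdot M^{n-c}\leq N^c\cdot M^{n-c}.$$
The case $j=c$ is the proposition.

Take $Y_0=\OX$. Let $j<c$, and let $Y$ be a component of $Y_j$. Then $Y\cap X$
strictly contains some $Z_i$, so some $s_\alpha$ is nonzero on $Y$. By
\cite[Theorems 14.7 and 14.9]{Mat},
$$e_i(\operatorname{div}(s_\alpha|_Y))\geq\mu\,e_i(Y)\quad\text{for all }i.$$
Replace each $Y$ by $\operatorname{div}(s_\alpha|_Y)$, and discard the components
which contain no $Z_i$. This defines $Y_{j+1}$. The bound on its intersection
number follows from Lemma \ref{compare}, since $N$ and $M$ are nef.
\end{proof}

The hypothesis on limit forms will be used only through the next lemma.

\begin{lem}\label{siu}
Let $N$ be globally generated. Let $(C_i)$ be a generic sequence of curves of
positive degree in $X$, and assume
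$\limsup_i (N\cdot\overline C_i)/\deg C_i\leq\theta$. Then
$N^n\leq n\theta\,N^{n-1}\cdot M$.
\end{lem}

\begin{proof}
Otherwise $N^n>n\theta'N^{n-1}\cdot M$ for a rational number $\theta'>\theta$. By
Siu's criterion \cite[Theorem 2.2.15]{Laz}, whose proof works in any
characteristic, $N-\theta'M$ is big. So a positive multiple of it is effective,
and $N\cdot\overline C_i\geq\theta'\deg C_i$ for all large $i$. This is a
contradiction.
\end{proof}

\section{Hypersurfaces containing many sections}\label{sec det}

In this section and the next two, $\sA\to X$ is simple, $\Gamma\simeq\Z^m$, and
$G$ is a limit form of $\Gamma$. For $a\in\Gamma_\R=\R^m$, let $|a|$ be the
maximum norm.

\subsection{Normalizations}\label{sec normal}

To prove Theorem \ref{thmmain}, we may replace $\sL$ by a positive power, and $X$
by a connected finite \'etale cover $X'$ of a smooth dense open subset, with any
projective embedding. Indeed, lift the curves $C_i$ of \eqref{limit} to $X'$. On a
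common projective model, the two hyperplane classes are nef and big, so the two
degrees are comparable along a generic sequence. After passing to a subsequence,
we get a limit form on $X'$ which is a positive multiple of $G$. Thus we may assume
the following.
\begin{itemize}
\item[(a)] $X$ is a smooth closed subvariety of an affine space $\A^u$, and degrees
are taken in $\PP^u$.
\item[(b)] $[2]^*\sL\simeq\sL^{\otimes4}$. The $\sO(X)$-algebra
$R=\bigoplus_{D\geq0}R_D$, with $R_D=H^0(\sA,\sL^{\otimes D})$, is generated by a
basis $z_0,\dots,z_w$ of $R_1$. The identity section is defined by
$z_1=\dots=z_w=0$.
\item[(c)] The $p$-rank of the fibers is constant. The group scheme $\sA[\ell]$ is
constant for a prime $\ell\geq3$ different from $p$.
\item[(d)] All these data, the elements of $\Gamma$ and the sections of
$\sA[\ell]$ are defined over a finite field $\F_{q_0}$.
\end{itemize}
By (b), $\sA$ is embedded in $X\times\PP^w$. Let $\Delta$ be the degree of the
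fibers. The formation of $R_D$ commutes with base change, and its rank is
$\Delta D^g/g!\geq D^g$. Fix an integer
\begin{equation}\label{kappa}
\kappa\geq2g\quad\text{with}\quad\kappa^g>(2g+1)^m\Delta.
\end{equation}

Given finitely many sections $a$ of $\sA$, let $\OX$ be the closure of the graph
of the corresponding maps $X\to\PP^w$ in $\PP^u\times\prod_a\PP^w$. Let $M$ and
$N_a$ be the pull-backs of $\sO(1)$ from the factors. We enlarge the finite set
of sections whenever needed.

The $[2]^*z_i$ are quartic forms in $z_0,\dots,z_w$ with coefficients in
$\sO(X)$, and they have no common zero on $\sA$. So there is $e_*\geq4$ such that
\begin{equation}\label{null}
R_e=R_{e-4}\cdot[2]^*R_1,\qquad e\geq e_*.
\end{equation}
In particular, each $z_i^{e_*}$ is a combination of these quartic forms. A fixed
element of $\sO(X)$ has $O(\deg C)$ poles on a curve $C\subset X$. Hence the Weil
height $h_C$ on $\sA(\overline{k(C)})\subset\PP^w(\overline{k(C)})$ satisfies
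$h_C(2Q)=4h_C(Q)+O(\deg C)$. Summing a geometric series gives
\begin{equation}\label{tate}
h_C(Q)=\hat h_C(Q)+O(\deg C),
\end{equation}
uniformly in $C$ and $Q$. Note that $h_C(a)=N_a\cdot\overline C$. For a fixed
section $a$ we have $h_C(a)\ll\deg C$. Therefore
\begin{equation}\label{upper}
\hat h_C(a)\ll|a|^2\deg C,\qquad a\in\Gamma_\R.
\end{equation}

\subsection{Interpolation determinants}

Let $\Sigma\subset\Gamma$ be finite. For a point $y$ of the scheme $X$, let
$\nu(\Sigma,y)$ be the cardinality of the image of $\Sigma$ in $\sA_y$. For an
integer $D\geq1$, let $\sB(\Sigma,D)$ be the set of $y$ such that some nonzero
element of $H^0(\sA_y,\sL^{\otimes D})$ vanishes on this image. It is closed, it
increases with $D$, and
\begin{equation}\label{trivial}
\nu(\Sigma,y)<D^g\quad\Longrightarrow\quad y\in\sB(\Sigma,D).
\end{equation}

\begin{pro}\label{cover}
Let $r\geq1$ and $\delta\geq0$ satisfy $|a|\leq r$ and $G(a)\leq\delta$ for all
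$a\in\Sigma$. Assume $\sB(\Sigma,\kappa^nD)\neq X$. Then $\sB(\Sigma,D)$ is
covered by a finite set $\sZ$ of proper subvarieties of $X$ with the following
properties.
\begin{itemize}
\item[(1)] Each $Z\in\sZ$ is an irreducible component of both
$\sB(\Sigma,\kappa^iD)$ and $\sB(\Sigma,\kappa^{i+1}D)$ for some $0\leq i<n$.
\item[(2)] The degrees of the elements of $\sZ$ of codimension $c$ have sum
$\ll(Dr^2)^c$.
\item[(3)] The number of elements of $\sZ$ of dimension $0$ is
$\ll(Dr^2)^{n-1}(D\delta+\log 2D)$.
\end{itemize}
\end{pro}

If we used the monomials of degree $D$ to generate $R_D$, the error in
\eqref{tate} would be multiplied by $D$. The following generators multiply it only
by $\log 2D$.

\begin{lem}\label{digits}
For every $D\geq1$, there are integers $0\leq e_j<e_*$, indexed by
$0\leq j\leq\log_4D$ and with $\sum_j4^je_j=D$, such that the $\sO(X)$-module
$R_D$ is generated by the products $\prod_j[2^j]^*f_j$, where $f_j$ is a monomial
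of degree $e_j$ in $z_0,\dots,z_w$.
\end{lem}

\begin{proof}
This is clear if $D<e_*$. Otherwise write $D=e_0+4D'$ with $e_*-4\leq e_0<e_*$. By
\eqref{null}, $R_D=R_{e_0}\cdot[2]^*R_{D'}$. Apply induction to $D'$.
\end{proof}

The pull-backs of these generators by a section $a$ extend to global sections of
the globally generated line bundle $N_{a,D}=\sum_je_jN_{2^ja}$ on $\OX$. By
\eqref{tate},
\begin{equation}\label{entry}
N_{a,D}\cdot\overline C=D\,\hat h_C(a)+O(\log(2D)\deg C).
\end{equation}
Form the matrix $E(\Sigma,D)$ of these sections, with rows indexed by the
generators and columns indexed by $a\in\Sigma$. Its rank at $y\in X$ is the rank
of the map which evaluates $H^0(\sA_y,\sL^{\otimes D})$ on $\Sigma$. So
$\sB(\Sigma,D)$ is the common zero set in $X$ of its minors of size
$\operatorname{rank}R_D$.

\begin{proof}[Proof of Proposition \ref{cover}]
Let $\sZ$ be the set of all subvarieties satisfying (1). Given
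$x\in\sB(\Sigma,D)$, choose $x\in Z_0\subset\dots\subset Z_n$, where $Z_i$ is a
component of $\sB(\Sigma,\kappa^iD)$. All of them have dimension less than $n$, so
two consecutive ones are equal. Hence $\sZ$ covers $\sB(\Sigma,D)$.

Fix $0\leq i<n$. Put $D'=\kappa^{i+1}D$ and $d=\operatorname{rank}R_{D'}$. Let $Z$
be a common component of $\sB(\Sigma,D'/\kappa)$ and $\sB(\Sigma,D')$. At
$\eta_Z$, a nonzero section of degree $D'/\kappa$ vanishes on $\Sigma$. Its
multiples of degree $D'$ form a space of dimension $(1-1/\kappa)^gd\geq d/2$. So
$E(\Sigma,D')$ has rank at most $d/2$ at $\eta_Z$. By row operations over
$\sO_{X,\eta_Z}$, every minor of size $d$ vanishes there to order at least $d/2$.

Choose a basis $b_1,\dots,b_s\in\Sigma$ of the real span of $\Sigma$ which spans a
parallelepiped of maximal volume. By Cramer's rule, every $a\in\Sigma$ is a
combination of the $b_j$ with coefficients in $[-1,1]$. Hence
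$\hat h_C(a)\leq m\sum_j\hat h_C(b_j)$. Put
$$N=m\sum_jN_{b_j,D'}+\lceil c_0\log 2D\rceil M$$
for a large constant $c_0$. Then $N_{a,D'}\preceq N$ for all $a\in\Sigma$ by
\eqref{entry}. So each minor is a section of a line bundle which is $\preceq dN$.
By Proposition \ref{bezout}, the degrees of the $Z$ of codimension $c$ have sum at
most $2^cN^c\cdot M^{n-c}$.

By \eqref{upper} and \eqref{entry}, $N\cdot\overline C\ll Dr^2\deg C$ for all
curves $C\subset X$. Lemma \ref{compare} gives $N^c\cdot M^{n-c}\ll(Dr^2)^c$, which
proves (2). Along the sequence of curves in \eqref{limit}, we have
$$\limsup_{j\to\infty}\frac{N\cdot\overline C_j}{\deg C_j}\ll D\delta+\log2D.$$
Lemma \ref{siu} then gives $N^n\ll(Dr^2)^{n-1}(D\delta+\log2D)$, which proves (3).
\end{proof}

\subsection{Zero estimates}

The next lemma is the zero estimate without multiplicities of \cite{MW,Phi}. We
include the proof to show that it holds in characteristic $p$.

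\begin{lem}\label{zero}
Let $A$ be a geometric fiber of $\sA\to X$. Let $\Sigma$ be a finite set of points
of $A$ containing $0$. Assume that a nonzero section $s$ of $\sL^{\otimes D}$ on
$A$ vanishes on $\Sigma(g)$. Then there is an abelian subvariety $H\neq A$ with
$$\#\big((\Sigma+H)/H\big)\cdot\deg H\leq\Delta D^{g-\dim H}.$$
\end{lem}

\begin{proof}
Put $V_j=\bigcap_{\sigma\in\Sigma(j)}(\{s=0\}-\sigma)$. Then
$A\neq V_0\supset\dots\supset V_g\ni0$. So there are $j<g$ and a component $Y$ of
$V_j$ of maximal dimension which is contained in $V_{j+1}$. The set
$$T=\{t\in A:Y+t\subset V_j\}=\bigcap_{y\in Y}(V_j-y)$$
contains $\Sigma$. For $t\in T$, the variety $Y+t$ is one of the finitely many
components of $V_j$. Thus $T$ is a finite union of cosets of the reduced identity
component $H$ of the stabilizer of $Y$, and $\dim H\leq\dim Y<g$. Moreover, $T$ is
cut out by translates of $s$. These are sections of line bundles numerically
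equivalent to $D\sL$. Apply Proposition \ref{bezout} on $A$ with $M=\sL$, $N=D\sL$
and $\mu=1$.
\end{proof}

A special fiber of $\sA$ need not be simple. The following lemma lets us avoid the
fibers with an abelian subvariety of small degree.

\begin{lem}\label{nonsimple}
Let $D\geq1$ be an integer. The points $x\in X(k)$ for which $\sA_x$ has an abelian
subvariety $0\neq H\neq\sA_x$ of degree at most $D$ lie in the support of an
effective divisor on $X$ of degree $\ll D^{4g^2}$.
\end{lem}

\begin{proof}
Choose a prime $l\neq p$ with $\Delta D^g<l\ll D^g$. Let $X'$ be a connected
component of $\sA[l]\setminus\{0\}$. Let $\Sigma$ be the cyclic group generated by
the tautological section of $\sA\times_XX'$. Then $\Sigma(g)=\Sigma$. Since $\sA$
is simple, Lemma \ref{zero} shows that no nonzero section of degree $D$ vanishes on
$\Sigma$ at the generic point of $X'$. So the matrix $E(\Sigma,D)$, formed over
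$X'$, has a nonzero minor of size $\operatorname{rank}R_D$.

The estimate \eqref{entry} holds over $X'$ with the same constant if degrees are
measured by the pull-back of $M$, because \eqref{tate} holds for all algebraic
points. The sections in $\Sigma$ have canonical height $0$. By Lemma
\ref{compare}, the divisor of the minor has degree $\ll D^g\log(2D)\deg(X'/X)$.
Push it forward to $X$ and sum over all $X'$. We get an effective divisor of degree
$\ll D^{g+1}l^{2g}\ll D^{4g^2}$.

Now let $H\subset\sA_x$ be as in the statement. As a subvariety of $\PP^w$ of
degree at most $D$, it is cut out set-theoretically by forms of degree $D$. So a
nonzero section of $\sL^{\otimes D}$ on $\sA_x$ vanishes on $H$. A point of order
$l$ of $H$ is a point over $x$ of some $X'$, and the chosen minor vanishes there.
\end{proof}

\section{Traces of Frobenius}\label{sec frob}

Keep the conditions (a)--(d), and let $q$ be a power of $q_0$. Let $\sV$ be the
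first higher direct image of $\Q_\ell$ under $\sA\to X$. For $x\in X(\F_q)$, write
$t_x\sqrt q$ for the trace of Frobenius on $\sV_x$. By Weil's theorem, $t_x$ is
real, $|t_x|\leq2g$, and
\begin{equation}\label{order}
\#\sA_x(\F_q)=q^g-t_xq^{g-1/2}+O(q^{g-1}).
\end{equation}
Moreover, an abelian variety of dimension $e$ over $\F_q$ has at most $(4q)^e$
rational points.

We use the trace formula together with the main theorem of Deligne
\cite[Th\'eor\`eme 3.3.1]{Del}: if a lisse sheaf is pure of weight $j$, then its
group $H^i_c$ has weights at most $i+j$.

\subsection{Points of large trace}

\begin{lem}\label{large}
There are $\epsilon>0$ and infinitely many powers $q$ of $q_0$ such that at least
$\epsilon q^n$ points $x\in X(\F_q)$ satisfy $|t_x|>2g-\frac12$.
\end{lem}

\begin{proof}
Let $V$ be a stalk of $\sV$. Up to a Tate twist, $H^{2n}_c(X,\sV^{\otimes2j})$ is
the space of coinvariants of $V^{\otimes2j}$ under the geometric fundamental
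group. It is pure of weight $2n+2j$. Since $V$ is geometrically self-dual, its
dimension $b_j$ satisfies
$$b_j\geq\dim\End_{\mathrm{GL}(V)}(V^{\otimes j})
=\int_{\mathrm U(2g)}|\operatorname{tr}|^{2j},$$
where the Haar measure has mass $1$. The $2j$-th root of the integral tends to
$2g$. Fix $j$ with $b_j>4(2g-\frac12)^{2j}$.

Let $\lambda_1,\dots,\lambda_{b_j}$ be the eigenvalues of the Frobenius of
$\F_{q_0}$ on this space, divided by $q_0^{n+j}$. They lie on the unit circle. By
Dirichlet's theorem, there are infinitely many $s\geq1$ with
$\operatorname{Re}\lambda_i^s\geq\frac12$ for all $i$. For $q=q_0^s$ with such an
$s$ large enough,
$$\sum_{x\in X(\F_q)}t_x^{2j}\geq\frac{b_j}2q^n-O(q^{n-1/2})
\geq2\big(2g-\tfrac12\big)^{2j}q^n.$$
The lemma follows, since $\#X(\F_q)\sim q^n$ and $|t_x|\leq2g$.
\end{proof}

\subsection{Curves with large torsion}

\begin{pro}\label{isotrivial}
There is a constant $c_1>0$ with the following property. Let $C\subset X$ be a
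curve defined over $\F_q$. Assume that
\begin{itemize}
\item[(1)] $\deg C\leq c_1q^{1/4}$;
\item[(2)] some $x\in C(\F_q)$ satisfies $|t_x|>2g-\frac12$;
\item[(3)] the image of $\Gamma$ in $\sA(C)$ contains a finite subgroup $T$ of
order at least $c_1^{-1}q^{g-1/2}$.
\end{itemize}
Then $C$ is isotrivial.
\end{pro}

\begin{proof}
Let $y\in C(\F_q)$. For every $l\geq1$, specialization from the geometric generic
fiber of $\sA[l]$ over $C$ to $\sA_y[l](k)$ is surjective, because $\sA[l]$ is
finite and flat. Both groups have the same order by (c), so the map is bijective.
Thus $T$ injects into $\sA_y(k)$, and its image lies in $\sA_y(\F_q)$ by (d).

So $\#T$ divides $\#\sA_y(\F_q)-\#\sA_x(\F_q)$, which is $O(q^{g-1/2})$. If $c_1$
is small, the difference is zero. By \eqref{order},
\begin{equation}\label{constant}
t_y=t_x+O(q^{-1/2}),\qquad y\in C(\F_q).
\end{equation}

Let $\widetilde C$ be the normalization of $C$, and put $d=\deg C$. It is a smooth
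affine curve of genus at most $d^2$ with at most $d$ points at infinity. By (c),
the geometric monodromy group of $\sV$ is a pro-$\ell$ group, so $\sV$ is tame on
$\widetilde C$. The Grothendieck--Ogg--Shafarevich formula gives
$\dim H^1_c(\widetilde C,\sV)\ll d^2$. Let $b=\dim H^2_c(\widetilde C,\sV)$, which
is the dimension of the geometric coinvariants. Then
$$\Big|\sum_{y\in\widetilde C(\F_q)}t_y\Big|\leq bq+O(d^2\sqrt q),\qquad
\#\widetilde C(\F_q)=q+O(d^2\sqrt q).$$
With \eqref{constant} and (1), this gives $|t_x|\leq b+O(c_1^2)$. If $c_1$ is small,
then $b=2g$ by (2).

Hence the geometric monodromy on $\widetilde C$ is trivial. In other words, all
$\ell$-power torsion points of $A=\sA_{\eta_C}$ are rational over $k(C)$. By the
Lang--N\'eron theorem \cite{Con}, the quotient of $A(k(C))$ by the $k$-points of
the $k(C)/k$-trace is finitely generated. The group $A[\ell^\infty]$ is divisible
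and Zariski dense, so it lies in the image of the trace, and this image is all of
$A$. Thus $C$ is isotrivial.
\end{proof}

\section{Proof of the main results}\label{sec final}

We first prove Theorem \ref{thmmain}, under the conditions (a)--(d). Since $X$ may
be replaced by any dense open subset, it suffices to find one curve of the required
kind.

Let $q$ tend to infinity through the values given by Lemma \ref{large}. Put
$$I=q^{4g/m},\qquad J=I^{5g}.$$
Since $m\geq160g^2(g^2+n)$, we have
\begin{equation}\label{sizes}
I^{16g^3}=o(q),\qquad J^{8n}=o(q).
\end{equation}
We will use the elementary bound
\begin{equation}\label{points}
\#(Z\cap\F_q^u)\leq q^{\dim Z}\deg Z
\end{equation}
for any subvariety $Z$ of $\A^u_k$. It follows by induction, on cutting $Z$ by the
$q$ rational level sets of a non-constant coordinate function.

\subsection{Two boxes}

Define a norm on $\Gamma_\R$, and subsets of $\Gamma$, by
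$$\|a\|=\max\{|a|,\ J^{n+1}G(a)^{1/2}\},\qquad
\Sigma_r=\{a\in\Gamma:\|a\|\leq r\}.$$
Every $a\in\Sigma_J$ satisfies $|a|\leq J$ and $G(a)\leq J^{-2n}$.

There are $\gg I^m$ elements $a\in\Gamma$ with $|a|\leq I/(2g)$. Since $G$ has
rank $\rho$, they can be divided into $\ll J^{(n+1)\rho}$ classes, each of diameter
at most $IJ^{-n-1}/g$ for the seminorm $G^{1/2}$. Taking differences within the
largest class, and using $\rho\leq m/(10g(n+1))$, we get
$$\#\Sigma_{I/g}\gg I^mJ^{-(n+1)\rho}\geq I^{m/2}=q^{2g}.$$
Apply Lemma \ref{zero} to $\Sigma_{I/g}$ in the geometric generic fiber, which is
simple. It shows that $\sB(\Sigma_I,D)=X$ only if $D\gg q^2$. So for large $q$,
\begin{equation}\label{proper}
\sB(\Sigma_J,5\kappa^nq)\subset\sB(\Sigma_I,5\kappa^nq)\neq X.
\end{equation}

Call a point $x\in X(\F_q)$ \emph{good} if
\begin{itemize}
\item[(i)] $|t_x|>2g-\frac12$;
\item[(ii)] $\nu(\Sigma_I,x)\geq\lfloor q/I^3\rfloor^g$;
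\item[(iii)] every abelian subvariety $0\neq H\neq\sA_x$ has degree greater than
$I^{4g}$.
\end{itemize}

\begin{lem}\label{good}
The number of good points is $\gg q^n$.
\end{lem}

\begin{proof}
By Lemma \ref{large}, it suffices to show that (ii) and (iii) fail for $o(q^n)$
points. For (iii), this follows from Lemma \ref{nonsimple}, \eqref{sizes} and
\eqref{points}.

A point where (ii) fails lies in $\sB(\Sigma_I,\lfloor q/I^3\rfloor)$ by
\eqref{trivial}. By \eqref{proper}, Proposition \ref{cover} applies to this set
with $r=I$. By its part (2) and \eqref{points}, the number of such points is
$$\ll\sum_{c=1}^n(q/I)^cq^{n-c}\ll q^n/I. \qedhere$$
\end{proof}

\subsection{Components through good points}

For every $x\in X(\F_q)$, we have $\nu(\Sigma_J,x)\leq(4q)^g$. Hence
$X(\F_q)\subset\sB(\Sigma_J,5q)$. Apply Proposition \ref{cover} with
$\Sigma=\Sigma_J$, $D=5q$, $r=J$ and $\delta=J^{-2n}$. We get a set $\sZ$ of proper
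subvarieties which covers $X(\F_q)$ and satisfies
\begin{equation}\label{total}
\sum_{Z\in\sZ,\ \codim Z=c}\deg Z\ll(qJ^2)^c.
\end{equation}
The number of its elements of dimension $0$ is
\begin{equation}\label{isolated}
\ll(qJ^2)^{n-1}(qJ^{-2n}+\log q)=o(q^n).
\end{equation}

\begin{pro}\label{component}
Let $q$ be large, and let $Z\in\sZ$ contain a good point $x$. Then
$\deg Z\ll J^{2n}$, and every element of $\Sigma_I$ is torsion on $Z$.
\end{pro}

\begin{proof}
There is $D=5\kappa^iq\ll q$ such that $Z$ is a component of both
$\sB(\Sigma_J,D)$ and $\sB(\Sigma_J,\kappa D)$. We first prove that
\begin{equation}\label{few}
\nu(\Sigma_J,\eta_Z)<(\kappa D)^g.
\end{equation}

Let $A$ be the geometric fiber of $\sA$ at $\eta_Z$. By Lemma \ref{zero}, there is
an abelian subvariety $H\neq A$, of dimension $e$ say, such that
\begin{equation}\label{obstruction}
\nu_H\deg H\leq\Delta D^{g-e}.
\end{equation}
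Here $\nu_H$ is the cardinality of the image of $\Sigma_{J/g}$ in $A/H$.

Choose a valuation ring of $\overline{k(Z)}$ which dominates $\sO_{Z,x}$ and has
residue field $k$. The closure of $H$ over this ring is a flat and proper subgroup
scheme with connected fibers. Its reduced special fiber is an abelian subvariety
$H_x\subset\sA_x$ of dimension $e$, with $\deg H_x\leq\deg H$. Since $\sA_x[\ell]$
is rational over $\F_q$ and $\ell\geq3$, all endomorphisms of $\sA_x$ are defined
over $\F_q$ by \cite[Theorem 2.4]{Sbg}. The variety $H_x$ is the image of an
endomorphism, so it is defined over $\F_q$ too. Hence a coset of $H_x$ contains at
most $(4q)^e$ points of $\sA_x(\F_q)$. As $\Sigma_I\subset\Sigma_{J/g}$, condition
(ii) gives
$$\nu_H\geq\nu(\Sigma_I,x)/(4q)^e\gg q^{g-e}I^{-3g}.$$
By \eqref{obstruction}, $\deg H_x\ll I^{3g}$. For large $q$, condition (iii) now
forces $e=0$. So \eqref{obstruction} reads
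$\nu(\Sigma_{J/g},\eta_Z)\leq\Delta D^g$.

By comparing volumes, a subset of $\Sigma_J$ with mutual distances greater than
$J/g$ has at most $(2g+1)^m$ elements. A maximal such subset gives a covering of
$\Sigma_J$ by at most $(2g+1)^m$ translates of $\Sigma_{J/g}$. Together with
\eqref{kappa}, this proves \eqref{few}.

Next we bound the degree. Let $Y\subset X$ be the common zero set of those
$a\in\Sigma_{2J}$ which vanish on $Z$. For $y\in Y$, we have
$\nu(\Sigma_J,y)\leq\nu(\Sigma_J,\eta_Z)$. By \eqref{few} and \eqref{trivial},
$$Z\subset Y\subset\sB(\Sigma_J,\kappa D).$$
So $Z$ is a component of $Y$. By (b), $Y$ is cut out by sections of line bundles
$N_a$ with $|a|\leq2J$. These satisfy $N_a\cdot\overline C\ll J^2\deg C$ by
\eqref{tate} and \eqref{upper}. Proposition \ref{bezout} gives $\deg Z\ll J^{2n}$.

Finally, suppose that some element of $\Sigma_I$ is not torsion on $Z$. Then there
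is a homomorphism $\phi:\Gamma\to\R$ which factors through the image of $\Gamma$ in
$\sA(Z)$ and is not zero on $\Sigma_I$. Choose $a\in\Sigma_I$ with $\phi(a)$
maximal. For $0\leq j\leq(J/I-1)/3$, the sets $\Sigma_I+3ja$ lie in $\Sigma_J$, and
their images under $\phi$ are disjoint. Hence
$$\nu(\Sigma_J,\eta_Z)\gg\frac JI\,\nu(\Sigma_I,x)\gg I^{2g-1}q^g.$$
For large $q$, this contradicts \eqref{few}.
\end{proof}

\subsection{Cutting down to a curve}

For a subvariety $Z\subset X$, let $\gamma(Z)$ be the number of good points on $Z$
divided by $\deg Z$. By Lemma \ref{good} and \eqref{isolated}, the elements of
$\sZ$ of positive dimension contain $\gg q^n$ good points. By \eqref{total}, one of
them satisfies
$$\gamma(Z)\gg q^{\dim Z}J^{-2n}.$$

If $\dim Z\geq2$, cut $Z$ by the $q$ rational level sets of a coordinate function
which is not constant on $Z$. The components of these sections contain all good
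points of $Z$. Each has degree at most $\deg Z$, and their degrees have sum at most
$q\deg Z$. So one component $Z'$ satisfies $\gamma(Z')\geq\gamma(Z)/q$. Repeating
this step and using Proposition \ref{component}, we reach a curve $C\subset Z$ with
$$\deg C\ll J^{2n},\qquad\gamma(C)\gg qJ^{-2n}.$$
By \eqref{sizes}, $C$ contains more than $(\deg C)^2$ points of $\F_q^u$. They also
lie on the conjugate of $C$ under the Frobenius of $\F_q$. By B\'ezout's
inequality the two curves coincide, so $C$ is defined over $\F_q$.

We check the hypotheses of Proposition \ref{isotrivial}. We have
$\deg C=o(q^{1/4})$ by \eqref{sizes}. The curve $C$ contains a good point $x$. By
Proposition \ref{component}, $\Sigma_I$ generates a finite subgroup $T$ of $\sA(C)$,
and
$$\#T\geq\nu(\Sigma_I,x)\gg q^gI^{-3g},\qquad I^{3g}=o(q^{1/2}).$$
So $C$ is isotrivial for large $q$. If $G=0$, then $\Sigma_I$ contains a basis of
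$\Gamma$, and all of $\Gamma$ is torsion on $C$. This completes the proof of
Theorem \ref{thmmain}. \qed

\subsection{Applications}

A variety over $k$ has only countably many closed subsets. So if every dense open
subset meets a curve with a given property, we can choose a generic sequence of
such curves. We may also let the property become stronger along the sequence.

\begin{proof}[Proof of Corollary \ref{cor spec}]
Put $\rho=\lfloor m/(10g(n+1))\rfloor$. If the statement fails, there is a generic
sequence of curves along which the $(\rho+1)$-th largest eigenvalue of
$\hat h_C/\deg C$ tends to $0$. A subsequence gives a limit form of rank at most
$\rho$. By Theorem \ref{thmmain}, this contradicts maximal variation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bog}]
Extend $\sA$ and $\sL$ to a model $\sS$ of $S$, and let $X$ be the closure of $Y$
in the $m$-th fibered power. Then $n=\dim X=\dim Y+1$. After removing finitely
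many fibers over $B$, the embedding $Y\subset\PP^v_K$ which defines $h$ extends to
an embedding $X\subset\PP^v\times B$. Embed $B$ by a line bundle of degree $b>0$.
A point $y\in Y(\OK)$ defines a curve $C\subset X$ with
$$\deg C=[K(y):K]\,(h(y)+b),\qquad
\sum_{j=1}^m\hat h_C(P_j)=[K(y):K]\,\hat h(y).$$
Here $P_1,\dots,P_m$ are the coordinates, viewed as sections of the simple abelian
scheme $\sA\times_\sS X$. They generate a free group $\Gamma$ of rank $m$.

If the theorem fails, then $0$ is a limit form of $\Gamma$. By Theorem
\ref{thmmain}, $X$ contains a dense set of isotrivial curves on which all $P_j$ are
torsion. Such a curve is finite over $\sS$, so its image is an isotrivial curve of
$\sS$. These images are dense in $\sS$, which contradicts maximal variation.
\end{proof}

\begin{lem}\label{ordinary}
Let $\Omega/k$ be an algebraically closed field, and let $A$ be an ordinary abelian
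variety over $\Omega$ which is isogenous to one defined over $k$. Then $A$, its
polarizations and its torsion points are defined over $k$.
\end{lem}

\begin{proof}
Write $A=A_{0,\Omega}/H$, where $A_0$ is ordinary over $k$ and $H$ is finite. Then
$H$ lies in some $A_0[l]_\Omega$, which is the product of a constant group and a
connected diagonalizable group. The subgroup schemes of such a product are defined
over $k$. So $A$ is defined over $k$. Homomorphisms and torsion points of abelian
varieties do not change under an extension of algebraically closed fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ord}]
If $Y$ is defined over $k$, then its $k$-points are torsion and dense.

Conversely, assume that $Y$ has dense small points. After a finite extension of
$K$, we may assume that $Y$ is defined over $K$. Let $X$ be the ordinary locus of
its closure in $\mathfrak A^m\times B$. As in the previous proof, $0$ is a limit
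form of the group generated by the coordinates. By Theorem \ref{thmmain} and Lemma
\ref{ordinary}, the projection $X\to\mathfrak A^m$ contracts a dense set of curves.
So the closure $Y_0$ of its image has dimension at most $\dim X-1=\dim Y$. Since
$Y\subset Y_{0,\OK}$, we conclude that $Y=Y_{0,\OK}$.
\end{proof}

\begin{thebibliography}{DGH22}

\bibitem[Bom]{Bom} E.~Bombieri, \emph{Counting points on curves over finite fields
(d'apr\`es S.~A.~Stepanov)}, S\'eminaire Bourbaki 1972/73, Exp.~430.

\bibitem[Con]{Con} B.~Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the
Lang--N\'eron theorem}, Enseign. Math. 52 (2006).

\bibitem[Del]{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math.
IH\'ES 52 (1980).

\bibitem[DM]{DM} L.~DeMarco and N.~M.~Mavraki, \emph{Variation of canonical height
and equidistribution}, Amer. J. Math. 142 (2020).

\bibitem[DGH21]{DGH21} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in
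Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[DGH22]{DGH22} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{A consequence of
the relative Bogomolov conjecture}, J. Number Theory 230 (2022).

\bibitem[Fal]{Fal} G.~Faltings, \emph{Diophantine approximation on abelian
varieties}, Ann. of Math. 133 (1991).

\bibitem[Gao]{Gao} Z.~Gao, \emph{Generic rank of Betti map and unlikely
intersections}, Compos. Math. 156 (2020).

\bibitem[GH]{GH} Z.~Gao and P.~Habegger, \emph{The relative Manin--Mumford
conjecture}, arXiv:2303.05045.

\bibitem[GM]{GM} R.~Gupta and M.~R.~Murty, \emph{Primitive points on elliptic
curves}, Compos. Math. 58 (1986).

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves
and surfaces}, Ann. of Math. 155 (2002).

\bibitem[K\"uh]{Kuh} L.~K\"uhne, \emph{The relative Bogomolov conjecture for
fibered products of elliptic curves}, arXiv:2103.06203.

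\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem[LLY]{LLY} A.~Lin, F.~Lu and J.~W.~Yap, \emph{Uniform height gaps in
arbitrary characteristics}, arXiv:2610.11905.

\bibitem[Loo]{Loo} N.~Looper, \emph{Arakelov--Green's functions for dynamical
systems on projective varieties}, preprint, 2024.

\bibitem[MW]{MW} D.~Masser and G.~W\"ustholz, \emph{Zero estimates on group
varieties I}, Invent. Math. 64 (1981).

\bibitem[Mat]{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge
University Press, 1986.

\bibitem[Phi]{Phi} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes
alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem[Sbg]{Sbg} A.~Silverberg, \emph{Fields of definition for homomorphisms of
abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem[Sil]{Sil} J.~H.~Silverman, \emph{Heights and the specialization map for
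families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem[XY]{XY} J.~Xie and X.~Yuan, \emph{Geometric Bogomolov conjecture in
arbitrary characteristics}, Invent. Math. 229 (2022).

\bibitem[YZ]{YZ} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on
quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Zha]{Zha} S.-W.~Zhang, \emph{Small points and Arakelov theory},
Proceedings of the ICM (Berlin, 1998), Vol.~II.

\end{thebibliography}

\end{document}
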